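# Global Regularity of the $\bar\partial$–Neumann Problem Depends on Arithmetic

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

For a pseudoconvex domain $\Omega\Subset\mathbb C^2$ with $C^\infty$ boundary, let $N$ be the Neumann operator on $(0,1)$ forms and $B$ the Bergman projection. Both are bounded on $L^2(\Omega)$. Either is called *globally regular* if it preserves $C^\infty(\overline\Omega)$. By [BS1], $N$ is globally regular exactly when the projections onto $\bar\partial$-closed forms of degrees $0,1,2$ all are. In $\mathbb C^2$ the last two always are, so $N$ and $B$ are globally regular together.

Global regularity holds under any of the following hypotheses: finite type [Ca1], property (P) [Ca2], a plurisubharmonic defining function [BS2], the vanishing of a cohomology class that measures the winding of the boundary [BS3], or Diederich–Fornæss index one [LS]. Christ [Ch1], building on Barrett [B], proved that it fails for the worm domains of [DF], whose boundaries wind along a complex annulus. In all these results the answer is read off from the geometry of $\partial\Omega$. The problem of finding a condition that is both necessary and sufficient has remained; see [BS4], [Ch2]. We show that the answer can depend on Diophantine properties of the boundary.

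**Theorem.** *There are smooth functions $\rho_0,\rho_1$ such that the sets*
$$\Omega_\lambda=\{\rho_0+\lambda\rho_1<0\},\qquad 1\le\lambda\le2,$$
*are smoothly bounded pseudoconvex domains in $\mathbb C^2$ with the following properties.*

*(i) For every $\lambda$ outside a set of Hausdorff dimension zero, $N$ and $B$ are globally regular.*

*(ii) For every $\lambda$ in a dense $G_\delta$ set containing all the rationals, neither is globally regular. In fact $N$ does not map $C^\infty(\overline{\Omega_\lambda})$ into $H^1(\Omega_\lambda)$.*

*(iii) In suitable boundary coordinates, the set $\mathcal K$ of weakly pseudoconvex points and the winding form on $\mathcal K$ are independent of $\lambda$, and the Levi forms are comparable to one another.*

Thus the degenerate set, the size of the Levi form and the winding do not together determine global regularity.

A second kind of criterion is also excluded. Conditions such as property (P) require, for each $\varepsilon$, a smooth function or vector field satisfying strict inequalities on the boundary. A condition of this form holds on a $G_\delta$ set of parameters. The regular parameters form a dense set of first category, which by Baire's theorem is not a $G_\delta$. So no such condition is equivalent to global regularity. The situation resembles instead that of constant vector fields on a torus [GW].

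Our domains are worms whose annulus has been perforated by infinitely many small holes, over which the boundary is strictly pseudoconvex. A singularity doubles its frequency $\xi$ each time it travels around the annulus. A hole carrying Levi mass $2\pi\alpha$ acts on it as a magnetic solenoid, and a lattice of holes obstructs it unless $\alpha\xi$ is nearly an integer. We use masses proportional to $2^{-k}$ and to $\lambda2^{-k}$. For most $\lambda$, every singularity is obstructed on a positive proportion of its circuits. For rational $\lambda$, certain frequencies pass freely for a very long time.

The Aharonov–Bohm effect was brought into this subject by Christ and Fu [CF] in connection with compactness, and lattices of solenoids are used for that question in [Y]. A difficulty here is that circuits around the holes displace the leaves of the boundary. There is then no invariant annulus on which to base the scaling of [B] or the Mellin analysis of [Ch1]. We prove irregularity by constructing approximate solutions from Brownian motion on the leaves.

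The domains are defined in §1. In §2 the Theorem is reduced to two propositions. The first is proved in §§3 and 4, the second in §§5 and 6.

## 1. The Domains

Put $\beta=\log2$ and $R=10^4$. Where $z_2\ne0$, write
$$z_2=e^{2\pi v},\quad v=x+i\theta,\qquad z_1e^{-i\beta x}=\sigma+it,\qquad \kappa=t^2+x^2/R^2,$$
$$\zeta=z_1e^{-i\beta v}=2^\theta(\sigma+it),\qquad y=\operatorname{Im}\zeta .$$
Then $(\zeta,v)$ are holomorphic coordinates on the universal cover, whose deck transformation is $(\zeta,v)\mapsto(2\zeta,v+i)$. The hypersurface $\sigma=0$ is the Levi flat model of a worm.

The construction uses large constants $A',A,J$, chosen in that order, and a number $\mu\in[0,1]$ to be chosen in §5. For $j\ge J$ let
$$k_j=2^{j^2},\qquad a_j=2^{-k_j},\qquad d_j=4^{-j},\qquad r_j=\exp(-16^j).$$
Observe that
$$k_{j+1}/k_j\to\infty,\qquad k_{j+1}\le k_j^2,\qquad \log(1/r_j)=o(k_j).\tag{1.1}$$
Let $I_{j,0}=\frac14+2^{-j}[1,\frac98]$ and $I_{j,1}=\frac14+2^{-j}[\frac32,\frac{13}8]$. For $e=0,1$, a *center of type* $(j,e)$ is a point $c$ of the lattice $d_j\mathbb Z^2$ in the rectangle $[-R,R]\times I_{j,e}$ of the $v$ plane. There are $O(8^j)$ of them, and we call $j$ their generation. Set
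$$\alpha_c=a_j\lambda^e,\qquad r_c=(1+\mu)r_j .$$
The *holes* are the discs $|v-c-ik|<r_c$, $k\in\mathbb Z$.

Fix a real function $\mathcal E$, harmonic on $\mathbb C\setminus i\mathbb Z$, such that $\mathcal E(v+i)=2\mathcal E(v)$ and $\mathcal E-\log|v|$ is harmonic near $0$. It is obtained by expanding $2^{-\theta}\mathcal E$ in a Fourier series in $\theta$.

Fix also $r_*<1$ close to $1$, and a function $g$ with $g(r)=0$ for $r\ge1$ and
$$g(r)=\exp\big(-(1-r)^{-1/10}\big)\qquad\text{for } r_*\le r<1,$$
such that $\log|v|+g(|v|)$ is smooth and has positive Laplacian in the unit disc. To get it, extend $\Delta g$ inward to a positive radial function of total mass $2\pi$ and take its potential. We have $\Delta g\ge g$ for $r\ge r_*$.

Define
$$\psi(v)=\sum_c\alpha_c\Big(\mathcal E(v-c)+\sum_{k\in\mathbb Z}2^kg\big(|v-c-ik|/r_c\big)\Big).\tag{1.2}$$
By (1.1) the series converges in $C^\infty$ on compact sets, and it tends to $0$ there as $J\to\infty$. It is affine in $\lambda$, and $\psi(v+i)=2\psi(v)$. The function $\Delta\psi$ is positive in the holes and zero elsewhere. Its integral over the hole at $c+ik$ is $2\pi2^k\alpha_c$.

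Two further terms make the domain bounded. Let $\nu=1-\mu/10$ and $\kappa'=|z_1|^2+x^2/R^2$. Put
$$\eta=\exp\big(-A(\kappa-\nu)^{-1/10}\big)\ \text{ for }\kappa>\nu,\qquad \Theta=3\exp\big(A'-A'/(\kappa'-4)\big)\ \text{ for }\kappa'>4,$$
both being zero otherwise. Finally set
$$\Psi=\psi+2^\theta\eta,\qquad \rho=2^{-\theta}\Psi-\sigma+\Theta,\qquad\Omega_\lambda=\{\kappa'<5,\ \rho<0\}.$$

Let $s=\operatorname{Re}\zeta-\Psi(v,y)$. In the coordinates $(v,y,s)$, the $(0,1)$ vector fields are spanned by
$$\bar L=\partial_{\bar v}+\frac{i\Psi_{\bar v}}{1-i\Psi_y}\,\partial_y,\qquad \bar M=\partial_s+\frac{i}{1-i\Psi_y}\,\partial_y.\tag{1.3}$$
Both $\bar L$ and $2^\theta\bar M$ descend from the cover. Lebesgue measure is $|\mathcal J|^2dx\,d\theta\,dy\,ds$, where the Jacobian $\mathcal J=2\pi z_2e^{i\beta v}$ depends only on $v$. All our analysis takes place in
$$\mathcal V=\{\kappa<2,\ 0\le2^{-\theta}s<1/2\}\subset\overline{\Omega_\lambda},$$
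where $\Theta=0$ and the boundary is $\{s=0\}$.

**Lemma 1.** *$\Omega_\lambda$ is a smoothly bounded pseudoconvex domain. Where $\Theta=0$ its Levi form is comparable to $2^{-\theta}\Delta\psi+\eta''$, and elsewhere it is positive.*

*Proof.* The set $\{\Theta<\sigma\}$ is the product of a circle with a smooth convex body in $(\sigma,t,x)$. For large $A$ and $J$, $\Omega_\lambda$ is a small smooth perturbation of it.

When $\Psi=0$ we have $\bar L\kappa=x/R^2-i\beta t^2$. Hence in general $|L\kappa|\ge c>0$ for $\frac12\le\kappa\le5$. The complex Hessian of $\Psi-\operatorname{Re}\zeta$, evaluated on $L$, is
$$\tfrac14\Delta\psi+2^\theta\big(\eta''|L\kappa|^2+O(\eta'+\eta)\big).$$
Since $\eta''\ge cA\eta'\ge c^2A^2\eta$, this gives the assertion where $\Theta=0$.

The same computation applies on every level set of $\Psi-\operatorname{Re}\zeta$. So $\tilde\rho=\rho-\Theta$ satisfies
$$\partial\bar\partial\tilde\rho(Z,\bar Z)\ge-C|\tilde\rho||Z|^2-C|Z||Z\tilde\rho|$$
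on $\{\kappa'\le5\}$ for all $(1,0)$ vectors $Z$. If $Z$ is tangent to $\partial\Omega_\lambda$, then $\tilde\rho=-\Theta$ and $Z\tilde\rho=-\Theta'Z\kappa'$. As $\kappa'$ is strictly plurisubharmonic, the Levi form is at least
$$\Theta''|Z\kappa'|^2+c\Theta'|Z|^2-C\Theta|Z|^2-C\Theta'|Z||Z\kappa'|.$$
This is positive where $\Theta>0$, because $\Theta''\ge(A'-2)\Theta'$ and $\Theta'\ge A'\Theta$. ∎

In the boundary coordinates $(v,t)$, therefore, $\mathcal K$ is the set where $\kappa\le\nu$ and $v$ lies in no hole. The winding form is given by the $\partial_t$ component of $[\partial_t,\bar L]$, and on $\mathcal K$ this commutator equals $-\frac i2\beta\partial_t$. This proves (iii).

## 2. Two Classes of Parameters

**Definition 1.** A number $\lambda\in[1,2]$ is *typical* if there are $c>0$ and $C$ such that
$$\sum_{k=0}^{n-1}\big(\sin^2\pi2^k\xi+\sin^2\pi2^k\lambda\xi\big)\ge cn-C\qquad\text{for all } n\ge1\text{ and }\xi\in[1,2].$$

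**Definition 2.** A number $\lambda\in[1,2]$ is *resonant* if for infinitely many $j$ there is a fraction $p/m\in[1,2]$ with $1\le m\le j$ and $|\lambda-p/m|<2^{-k_{j+1}}$.

The resonant numbers form a $G_\delta$ set containing the rationals. The next lemma is a simple case of the counting argument of Erdős [E] and Kahane [K].

**Lemma 2.** *The numbers that are not typical form a set of Hausdorff dimension zero.*

*Proof.* If the binary digits of $\xi$ in places $k+1$ and $k+2$ differ, then $\sin^2\pi2^k\xi\ge\frac12$. Suppose that $\lambda$ is not typical, and let $0<c<\frac12$. For infinitely many $n$ there is then $\xi\in[1,2]$ such that $\xi$ and $\lambda\xi$ each change digit at most $cn$ times in the first $n$ places.

Hence $\lambda$ lies within $C2^{-n}$ of a set, independent of $\lambda$, having at most $C\big(\sum_{i\le cn}\binom ni\big)^2\le C2^{\varepsilon(c)n}$ elements. Here $\varepsilon(c)\to0$ as $c\to0$. The dimension is at most $\varepsilon(c)$ for every $c$. ∎

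The Theorem now follows from two propositions.

**Proposition 1.** *For every $\mu$ and every typical $\lambda$, $B$ preserves $C^\infty(\overline{\Omega_\lambda})$.*

**Proposition 2.** *For almost every $\mu$ the following holds: for every resonant $\lambda$, $N$ fails to map $C^\infty(\overline{\Omega_\lambda})$ into $H^1(\Omega_\lambda)$.*

## 3. Localization Near the Degenerate Set

The operator $B$ does not depend on the metric used for forms. In §§3 and 4 we keep Lebesgue measure, but use a smooth Hermitian metric on $\overline{\Omega_\lambda}$ in which $\bar L$ and $2^\theta\bar M$ are orthonormal on $\mathcal V$. For $(0,1)$ forms set $Du=(\bar\partial u,\bar\partial^*u)$. In the corresponding frame,
$$Du=(\bar Lu_2-2^\theta\bar Mu_1,\ -Lu_1-2^\theta Mu_2)$$
modulo terms of order zero. The boundary condition is $u_2=0$.

For $u$ in the domain of $D$ and supported in $\mathcal V$,
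$$\|u\|^2+\|\bar Lu\|^2+\|Lu\|^2+\|\bar Mu\|^2+\int_{s=0}\eta|u|^2\le C\|Du\|^2.\tag{3.1}$$
Norms are taken over $0\le\theta<1$. The first term is controlled by the exactness of the $L^2$ complex [H], which does not depend on the metric. The barred derivatives and the boundary integral are controlled by the Morrey–Kohn inequality and Lemma 1. Since $u_2$ vanishes on the boundary, all its first derivatives are then controlled, and the formula for $\bar\partial^*u$ bounds $Lu_1$.

Fix $F\in C^\infty(\overline{\Omega_\lambda})$. Then $BF=F-\bar\partial^*u$, where $u$ solves the Neumann problem with datum $\bar\partial F$. Local regularity at strictly pseudoconvex points [FK] shows that $u$ is smooth off $\mathcal K$.

Multiply $u$ by a cutoff that equals $1$ near $\mathcal K$ and is supported in $\mathcal V\cap\{\kappa<5/4\}$, and call the product $u$ again. For all $u'$ in the domain of $D$,
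$$\langle Du,Du'\rangle=\langle f_0,u'\rangle+\langle f_1,Du'\rangle,\tag{3.2}$$
where $f_0,f_1$ are smooth and supported in the same set.

Cutting off the contribution of $\eta$ where $\kappa\ge2$, we regard $D$ as defined for all $y\in\mathbb R$. By (1.3),
$$D=D_0+E_1\partial_y+E_0,\qquad|\partial^\gamma E_i|\le C_\gamma\,\eta\,(\log1/\eta)^{C_\gamma}.\tag{3.3}$$
Here $D_0$ has coefficients independent of $y$, and the $E_i(v,y)$ have compact support in $y$. The formal adjoint of $D$ has the same form.

Let $\xi$ be dual to $y$. A Fourier multiplier $m(\theta,\xi)$ descends from the cover if $m(\theta+1,\xi)=m(\theta,2\xi)$. It acts on components and preserves the boundary condition. Let $\{\Delta_k\}$ be a smooth dyadic partition of unity in $2^\theta|\xi|$.

Call a quantity *negligible* if it is $O(2^{-qk})$ for every $q$. Put
$$\Lambda_k=2^{k^{1/3}},\qquad O_k(p)=\{\eta\ge2^{-k}\Lambda_k^{\,p}\}.$$
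For fixed $p<p'$ and large $k$, the distance from $O_k(p')$ to the complement of $O_k(p)$ is at least $k^{-C}$. Call $f\in L^2$ *confined* if $\|\Delta_kf\|_{L^2(O_k(2))}$ is negligible.

**Lemma 3.** *Both $u$ and $Du$ are confined.*

*Proof.* Fix a large $k$. Choose functions $\varphi_0,\dots,\varphi_k$ of $2^{\theta-k}|\xi|$, supported in $[\frac18,8]$, with $\varphi_0=1$ on the support of $\Delta_k$. Choose functions $\chi_0,\dots,\chi_k$ of $\kappa$, supported in $O_k(1)$, with $\chi_0=1$ on $O_k(\frac32)$. In each family we require every function to equal $1$ near the support of its predecessor, and derivatives of order $q$ to be $O(k^{C_q})$.

Set $T_i=\chi_i\varphi_i$. The symbolic calculus with small parameter $2^{-k}$ shows that $[D,T_i]$ and $[D,T_i^*T_i]$ have norms $O(k^C)$. It also shows that they change negligibly when composed with $T_{i+1}$ on the right or with $T_{i+1}^*$ on the left. The part of $T_iu$ away from the support of $u$ is negligible in the graph norm of $D$, so (3.1) applies to $f=T_iu$. We omit negligible terms below.

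Since $\Psi_y$ is small, integration by parts gives
$$\|\partial_yf\|^2\le C\|\bar Mf\|^2+C\Big|\int_{s=0}\partial_yf\cdot\bar f\,\Big|.$$
Now $f$ has frequency comparable to $2^k$, and $\eta\ge2^{-k}\Lambda_k$ on its support. Thus (3.1) yields $\Lambda_k\|f\|^2\le C\|Df\|^2$, and
$$\Lambda_k^{1/2}\|T_iu\|\le C\|T_iDu\|+k^C\|T_{i+1}u\|.$$
On the other hand, (3.2) with $u'=T_i^*T_iu$ gives
$$\|T_iDu\|^2=-\langle Du,[D,T_i^*T_i]u\rangle\le k^C\|T_{i+1}Du\|\,\|T_{i+1}u\|.$$
So the numbers $e_i=\Lambda_k^{1/4}\|T_iu\|+\|T_iDu\|$ satisfy $e_i\le k^C\Lambda_k^{-1/8}e_{i+1}$. Iterating $k$ times shows that $e_0$ is negligible, which implies the lemma. ∎

## 4. Proof of Regularity

The effect of the holes is contained in the following inequality. Its main step is the magnetic Hardy inequality of [LW]; compare [CF] and [Y]. Write $D_y=-i\partial_y$.

**Lemma 4.** *For $f$ in the domain of $D$ and supported in $\mathcal V$,*
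$$\|\sin(\pi a_j\lambda^eD_y)f\|_{L^2(\theta\in I_{j,e})}\le Cd_j\|Df\|+C\|f\|_{L^2(\kappa\ge\nu+d_j)}.$$

*Proof.* Write $d=d_j$. Near $\{\kappa=\nu\}$ there is a real combination of $\operatorname{Re}L$ and $\operatorname{Im}L$ along which $\kappa$ increases at unit speed. Integrating along it for time $3d$ shows that $\|f\|_{L^2(\kappa\ge\nu-2d)}$ is bounded by the right side of the asserted inequality.

Let $\chi(\kappa)$ equal $1$ for $\kappa\le\nu-2d$ and $0$ for $\kappa\ge\nu-d$, with $|\chi'|\le C/d$. By the preceding bound and (3.1), it suffices to bound the left side, with $\chi f$ in place of $f$, by $Cd(\|L\chi f\|+\|\bar L\chi f\|)$.

On the support of $\chi$ we have $\eta=0$. After Fourier transformation in $y$, the real and imaginary parts of $2\bar L$ become the components of
$$\nabla_\xi=(\partial_x-i\xi\psi_\theta,\ \partial_\theta+i\xi\psi_x).$$
Fix $\xi$ and $s$, and let $\phi(v)$ be the transform of $\chi f$.

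Consider a circle about a center of type $(j,e)$, of radius between $d/2$ and $3d/4$. It encloses exactly one hole, so the flux through it is $2\pi a_j\lambda^e\xi$. Fourier series on the circle give
$$\sin^2(\pi a_j\lambda^e\xi)\int|\phi|^2\le Cd^2\int|\nabla_\xi\phi|^2 .$$
Integrate in the radius. The resulting inequality extends from the annulus to the whole disc of radius $3d/4$, by Poincaré's inequality for $|\phi|$ and the bound $|\nabla|\phi||\le|\nabla_\xi\phi|$. These discs cover $[-R,R]\times I_{j,e}$ with bounded overlap. Sum over them, and integrate in $\xi$ and $s$. ∎

We next define a weight, in the manner of Agmon [A], that grows only where Lemma 4 permits. From dilates of one Gevrey function of class $2$, construct cutoffs $0\le b_j(\xi)\le1$ equal to $1$ for $2^{k_j}\le|\xi|\le2^{k_{j+1}}$ and supported in $2^{k_j-1}\le|\xi|\le2^{k_{j+1}+1}$. Put
$$\delta_{j,e}(\xi)=b_j(\xi)\sin^2(\pi a_j\lambda^e\xi).$$
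Let $\gamma_{j,e}(\theta)$ increase smoothly from $0$ to $1$ across $I_{j,e}$, with $\gamma_{j,e}'\le C2^j$. Given $K\ge1$ and $j^*<\infty$, define for $0\le\theta\le1$
$$W=e^\omega,\qquad\omega(\theta,\xi)=K\sum_{j\le j^*}\sum_{e=0,1}\Big(\gamma_{j,e}(\theta)\delta_{j,e}(\xi)+\sum_{l\ge1}\delta_{j,e}(2^{-l}\xi)\Big).$$
Since $\omega(1,\xi)=\omega(0,2\xi)$, this multiplier descends. It is a symbol of order zero, so it locally preserves the domain of $D$.

*For the rest of this section constants may depend on $K$ and $u$, but not on $j^*$.*

The sum $\sum\delta_{j,e}$ is bounded and Lipschitz. Hence
$$|\omega(\theta,\xi)-\omega(\theta,\xi')|\le C\log(2+|\xi-\xi'|),$$
and in particular $1\le W\le C(1+|\xi|)^C$.

Because $k_{j+1}\le k_j^2$, the $q$-th derivative of $\delta_{j,e}$ at $|\xi|\sim2^k$ is at most $C^qq!^22^{-q\sqrt k}$. Sum in $l$, using $\sqrt{k-l}\ge\sqrt k-\sqrt l$, and exponentiate. This gives
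$$|\partial_\xi^qW|\le(Cq^22^{-\sqrt k})^q\,W\qquad\text{for }|\xi|\sim2^k,\ q\ge1.\tag{4.1}$$
Together these bounds imply
$$|W(\theta,\xi)-W(\theta,\xi')|\le C2^{-\sqrt k}(1+|\xi-\xi'|)^C\,W(\theta,\xi')\qquad\text{for }|\xi'|\sim2^k.\tag{4.2}$$

Multiply $W$ by a Gevrey cutoff to $|\xi|\sim2^k$, and integrate by parts $k$ times using (4.1). The kernel of this operator is then seen to be negligible, with its derivatives in $y$, at distances exceeding $k^{-C}$. The same holds for $\partial_\theta W$. There are two consequences.

First, if $f$ is confined, then $W\Delta_kf$ and $\partial_yW\Delta_kf$ are negligible in $L^2(O_k(3))$, as are $\Delta_kf$ and $\partial_y\Delta_kf$.

Second, the part of $\Delta_kWu$ away from the support of $u$ is negligible in the graph norm of $D$. So (3.1) and Lemma 4 apply to sums of the $\Delta_kWu$, up to the sum of these errors. In particular,
$$\|Wu\|\le C\|DWu\|+C.\tag{4.3}$$

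**Lemma 5.** *Let $\Sigma$ be the constant matrix multiplying $\partial_\theta$ in $D$. If $f$ is confined, then for every $\varepsilon>0$,*
$$\|[D,W]f-\Sigma\,\omega_\theta Wf\|\le\varepsilon\|Wf\|+C_{\varepsilon,f}.$$
*The corresponding statement holds for the formal adjoint of $D$.*

*Proof.* We have $[D_0,W]=\Sigma\omega_\theta W$. Consider $[E_1,W]\partial_y\Delta_kf$ for large $k$. Write $E_1=E'+E''$, with $E''$ supported in $O_k(3)$ and $E'$ supported outside $O_k(4)$. Both terms of $[E'',W]\partial_y\Delta_kf$ are negligible, by the first consequence above.

By (3.3), $|\partial_y^qE'|\le2^{-k}\Lambda_k^4k^{C_q}$. Fourier transformation and (4.2) therefore give
$$\|[E',W]\partial_y\Delta_kf\|\le k^C\Lambda_k^42^{-\sqrt k}\|W\Delta_kf\|.$$
The coefficients on the right are summable in $k$. Any fixed finite set of values of $k$ contributes only a constant. The term $E_0$ is treated in the same way. ∎

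**Lemma 6.** *For every $\varepsilon>0$, $\ \|\omega_\theta Wu\|\le\varepsilon\|DWu\|+C_\varepsilon$.*

*Proof.* Let $f_j$ be the sum of the $\Delta_kWu$ over $k_j-3\le k\le k_{j+1}+3$. The corresponding sums of the $\Delta_k$ are symbols of order zero, uniformly in $j$. By (4.3), $\|Df_j\|\le C\|DWu\|+C$.

For large $j$, the set $\{\kappa\ge\nu+d_j\}$ lies in $O_k(3)$ for all these $k$. So the norm of $f_j$ on that set is $O(2^{-k_j})$. Lemma 4 now gives
$$\|\gamma_{j,e}'\,\delta_{j,e}(D_y)Wu\|\le C2^jd_j\big(\|DWu\|+1\big).$$
Sum this over $j\ge j_\varepsilon$, noting that $2^jd_j=2^{-j}$. The terms with $j<j_\varepsilon$ involve bounded frequencies and contribute a constant. ∎

*Proof of Proposition 1.* Put $a=\|DWu\|$ and $f=Du-f_1$. The form $f$ is confined. By Lemmas 5 and 6 and (4.3), $\|Wf-DWu\|\le\varepsilon a+C_\varepsilon$. Taking $u'=W^2u$ in (3.2), we obtain
$$\langle Wf_0,Wu\rangle=\langle Wf,DWu\rangle+\langle[D,W]^*f,Wu\rangle .$$
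The left side is $O(a+1)$. The first term on the right differs from $a^2$ by at most $a(\varepsilon a+C_\varepsilon)$. In the last term apply Lemma 5 to the formal adjoint, move $\omega_\theta$ onto $Wu$, and use Lemma 6. This bounds it by $C(a+1)(\varepsilon a+C_\varepsilon)$. Hence $a\le C$, and so
$$\|WDu\|\le C\qquad\text{uniformly in }j^*.\tag{4.4}$$

Now let $j^*\to\infty$, and suppose that $2^n\le|\xi|<2^{n+1}$. For each $j$ with $k_j<n$, the numbers $a_j2^{-l}|\xi|$ with $l\ge1$ and $b_j(2^{-l}\xi)=1$ include
$$2^i\xi_0,\qquad 0\le i<\min(n,k_{j+1})-k_j,$$
where $\xi_0=2^{-n}|\xi|\in[1,2)$. There are only $o(n)$ such $j$. Since $\lambda$ is typical, the limit of $\omega$ is at least $K(cn/2-C)$.

As $K$ is arbitrary, (4.4) shows that all $y$ derivatives of $Du$ are in $L^2$. The same is therefore true of $BF$ near $\mathcal K$.

On holomorphic functions $\partial_y=(i+\Psi_y)\partial_\zeta$, so $\partial_\zeta^qBF\in L^2$ near $\mathcal K$ for all $q$. By Cauchy's estimates, its derivatives of order $p$ are $O(s^{-2-p})$, an exponent independent of $q$. Integrating $q$ times in $s$ shows that every derivative of $BF$ is bounded near $\mathcal K$. Elsewhere $BF$ is already known to be smooth. ∎

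## 5. Brownian Motion on the Leaves

Fix $j\ge J$ and a fraction $p/m\in[1,2]$ with $m\le j$. Constants in §§5 and 6 do not depend on these choices. Let $\alpha_c^0$ be the value of $\alpha_c$ when $\lambda=p/m$. Summing over centers of generation at most $j$, put
$$\psi^0=\sum_c\alpha_c^0\,\mathcal E(v-c),\qquad X=\partial_x-\psi^0_\theta\partial_y,\qquad Y=\partial_\theta+\psi^0_x\partial_y.$$
These do not depend on $\mu$, and $[X,Y]=0$ away from the poles of $\psi^0$.

We work on the cover, with the diffusion generated by $\frac12(X^2+Y^2)$. Its $v$ component is planar Brownian motion. The increment of $y$ is $\int(\psi_x^0\,d\theta-\psi^0_\theta\,dx)$, which is independent of the initial value of $y$.

Let $\mathcal O_\mu$ be the set where $\kappa<\nu$ and $v$ lies in no closed hole of generation at most $j$. It shrinks as $\mu$ increases. Fix a smooth function $0\le b(x,y)\le1$, equal to $1$ for $|x|\le R/2$, $|y|\le\frac18$, and supported in $|x|\le3R/4$, $|y|\le\frac14$.

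For a starting point with $\theta<0$, let $h_\mu$ be the expectation of $b$ at the first arrival at $\theta=0$, counting only paths that have stayed in $\mathcal O_\mu$. Denote by $\|\cdot\|_{(n)}$ the $L^2(dx\,d\theta\,dy)$ norm on the slab $-n\le\theta\le-n+1$, and set
$$Z_\mu(n)=\|h_\mu\|_{(n)} .$$

**Lemma 7.** *For all $\mu\in[0,1]$ and $n\ge1$, $\ c2^{-5n/8}\le Z_\mu(n)\le C2^{-n/2}$.*

*Proof.* The upper bound holds because $h_\mu\le1$ and $|y|\le2^\theta$ on its support.

Call a point *central* if $|x|\le R/2$ and $|t|\le\frac18$. Start at a central point with $0\le\theta\le\frac18$, and fix an integer $1\le k\le80$. Stop when $\theta$ reaches $k$ or $-1$. With probability at least $1/162$, it reaches $k$ and the displacement of $x$ is directed toward $0$. The stopping time has mean less than $1700$. So the probability that $x$ ever moves by $R/4$ is less than $3\cdot10^{-4}$.

The starting point is at distance at least $\frac18$ from every pole. Thus the probability of meeting a hole before any of these events is $O(\sum_{i\ge J}8^i/\log(1/r_i))$. Outside the holes, $\nabla\psi^0$ is uniformly small in the relevant rectangle when $J$ is large. By Doob's inequality, $y$ is then unlikely to move by $1/16$. Both error probabilities tend to $0$ as $J\to\infty$.

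Hence, with probability at least $2^{-10}$, the path avoids the holes, keeps $|x|\le3R/4$ and $|t|\le\frac12$, and ends at a central point with $\theta=k$. Such a path stays in $\mathcal O_\mu$.

Iterate, using the Markov property and the deck transformation. This gives $h_\mu\ge c2^{-n/8}$ at the central points with $-n\le\theta\le-n+\frac18$. They form a set of measure at least $c2^{-n}$. ∎

Put $\epsilon_j=k_{j+1}^{-3}$.

**Lemma 8.** *For almost every $\mu$, for all sufficiently large $j$, all fractions $p/m$ as above and all $n\le k_{j+1}$,*
$$Z_{\mu-\epsilon_j}(n)\le(1+10^{-3})Z_\mu(n).$$

*Proof.* The function $\log Z_\mu(n)$ is monotone in $\mu$, with total variation $O(n)$ by Lemma 7. So the inequality fails on a set of $\mu$ of measure $O(n\epsilon_j)$. The sum over $n$ and $p/m$ is $O(j^2/k_{j+1})$, which is summable in $j$. Apply the Borel–Cantelli lemma. ∎

Fix such a $\mu\in(0,1)$ from now on. Let $j$ be large, and abbreviate $h=h_{\mu-\epsilon_j}$ and $Z=Z_{\mu-\epsilon_j}$.

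**Lemma 9.** *There is an integer $n\in[k_{j+1}/32,\ k_{j+1}/8]$ such that, with $Z_*=Z(n)$,*
$$Z(i)\le2^{7(n-i)/8}Z_*\quad(i\le n),\qquad Z(i)\le2^{-(i-n)/4}Z_*\quad(i\ge n).\tag{5.1}$$
*Let $\ell=n+k_j$, and let $h^\flat$ be the part of $h_\mu$ due to paths that never reach $\theta=-\ell$. Then $\|h-h^\flat\|_{(n)}\le Z_*/10$.*

*Proof.* Let $n_0=k_{j+1}/16$. Let $\pi(i)$ be the continuous function vanishing at $0$, with slope $\frac78$ for $i<n_0$ and slope $\frac14$ for $i>n_0$. Choose $n$ to maximize $2^{\pi(i)}Z(i)$. Then (5.1) holds.

By Lemma 7, the maximized quantity is at least $c2^{n_0/4}$ at $n_0$. It is at most $C2^{3i/8}$ for $i\le n_0$, and at most $C2^{3n_0/8-(i-n_0)/4}$ for $i\ge n_0$. So the maximum exists and $n_0/2\le n\le2n_0$.

Since $0\le h_\mu\le h$, Lemma 8 gives
$$\|h-h_\mu\|_{(n)}^2\le Z(n)^2-Z_\mu(n)^2\le Z_*^2/400 .$$

It remains to estimate $h_\mu-h^\flat$. Let $H(v)$ be the $L^2(dy)$ norm of $h_\mu(v,\cdot)$. Increments of $y$ do not depend on $y$, so the strong Markov property and Minkowski's inequality show that $H$ has the submean value property. Hence $H\le C(Z(\ell)+Z(\ell+1))$ on the line $\theta=-\ell$. The same argument, stopped at that line, bounds the $L^2(dy)$ norm of $h_\mu-h^\flat$ by this quantity. By (5.1) it is $o(Z_*)$ as $j\to\infty$. ∎

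## 6. Proof of Irregularity

Let $\lambda$ be resonant, and let $j\to\infty$ through the indices of Definition 2, with their fractions $p/m$. Take $n$ and $\ell$ from Lemma 9, and set
$$\xi=m2^{2k_j+\ell},\qquad\tau=2^\theta\xi,\qquad\tau_i=2^{-i}\xi,\qquad P=2^{k_j/100}.$$
Then $\xi\le2^{k_{j+1}/4}$, and $\tau\ge2^{2k_j}$ for $\theta\ge-\ell$. In this section *negligible* means $O(\xi^{-q})$ for every $q$. By (1.1), $e^{-cP}$ is negligible.

Let $\mathcal U$ be the region $|x|<2R$, $-\ell<\theta<0$, $y\in\mathbb R$, with the sets $|v-c-ik|\le r_*r_c$ of generation at most $j$ removed. In $\mathcal U$ write
$$\Psi=\psi^0+\Gamma+\psi^1,\qquad\Gamma=2^\theta\eta+\sum_{c,k}\alpha_c^0\,2^kg\big(|v-c-ik|/r_c\big),$$
again summing over generations at most $j$. The remainder $\psi^1$ comes from the later generations and from $\lambda-p/m$. It is independent of $y$, and $|\nabla\psi^1|\le\xi^{-3}$.

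Set $G=\xi\Gamma$ and $V=(X^2+Y^2)G$. Both vanish on $\mathcal O_\mu$. Where $\kappa\le3$,
$$|\partial^\gamma G|\le P(G+1)\ \ (|\gamma|\le3),\qquad V\ge G,\qquad\{G\le P^5\}\subset\mathcal O_{\mu-\epsilon_j}.\tag{6.1}$$
Here $\partial^\gamma$ is a product of the fields $\partial_x,\partial_\theta,2^\theta\partial_y$.

To check the first inequality, note that differentiating a profile costs only powers of $1/r_j$ and of $\log\xi$, up to bounded terms. These are $2^{o(k_j)}$. The second follows from $\Delta g\ge g$ and the dominance of $\eta''$, as in Lemma 1. For the inclusion, outside $\mathcal O_{\mu-\epsilon_j}$ we have
$$G\ge c\tau a_j\exp(-C\epsilon_j^{-1/10})\ge2^{k_j-o(k_j)} .$$

Define
$$\mathbf X=X+i(YG),\qquad\mathbf Y=Y-i(XG),\qquad\mathbf D=\tfrac12(\mathbf X+i\mathbf Y).$$
Since $[X,Y]=0$, and adjoints are taken with respect to $dx\,d\theta\,dy$,
$$4\mathbf D\mathbf D^*=-\mathbf X^2-\mathbf Y^2+V=:\mathcal H.$$
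Modify $\mathcal H$ for $\kappa\ge2$ by cutting off the terms $XG,YG$ and interpolating $V$ to the constant $\xi$. Then $V\ge\min(G,2^{k_j})$ everywhere.

Let $w$ solve $\mathcal Hw=0$ in $\mathcal U$, with $w=b$ at $\theta=0$ and $w=0$ on the rest of the boundary. The energy norm $\|\mathbf Xw\|+\|\mathbf Yw\|+\|V^{1/2}w\|$ controls $\|w\|$, since
$$\|w\|^2=-2\operatorname{Re}\langle\mathbf Xw,xw\rangle\le4R\|w\|\,\|\mathbf Xw\|.$$
Thus $w$ exists and has energy $O(1)$. Difference quotients in $y$, followed by elliptic regularity in $v$, show that $w$ is smooth in $\mathcal U$, and bounded and continuous on its closure.

**Lemma 10.** *The functions $w,\mathbf Xw,\mathbf Yw$ are negligible in $L^2(G\ge2P^4)$. Moreover $\|w\|_{(n)}\ge Z_*/2$. With the convention $Z(0)=1$,*
$$\|w\|_{(i)}+\|\mathbf Xw\|_{(i)}+\|\mathbf Yw\|_{(i)}\le C\big(Z(i-1)+Z(i)+Z(i+1)\big),\tag{6.2}$$
$$\|\partial_yw\|+\|\mathbf X\partial_yw\|+\|\mathbf Y\partial_yw\|\le C\xi P^52^{-2k_j}Z_* .\tag{6.3}$$

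*Proof.* By Itô's formula, $w$ is the expectation of its boundary value at the exit point, multiplied by
$$\exp\Big(i\int(YG\,dx-XG\,d\theta)-\frac12\int V\Big).$$
The first integral is a real Stratonovich integral, and the second is taken with respect to time. This factor has modulus at most $1$, and it equals $1$ for paths in $\mathcal O_\mu$.

Suppose that a path meets $\{G\ge P^4\}$. Except with probability $O(e^{-cP})$, it moves less than $c/P$ in $(x,\theta,t)$ during the next $P^{-3}$ units of time. By (6.1), it then stays where $G$ and $V$ are at least $P^4/2$. Either it exits at a point where the boundary value is $0$, or it acquires a factor at most $e^{-P/4}$. So such paths contribute negligibly.

All other paths stay in $\mathcal O_{\mu-\epsilon_j}$. Hence for $\kappa\le2$, up to negligible errors,
$$|w-h^\flat|\le h-h^\flat,\qquad\text{and}\qquad w=0\ \text{ where }G\ge P^4.$$
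Lemma 9 now gives the lower bound for $\|w\|_{(n)}$. Caccioppoli's inequality, with a cutoff depending on $G/P^4$, gives the first assertion. With cutoffs in $\theta$ it gives (6.2) for $i\ge2$. The case $i=1$ is the energy bound.

By (5.1) and (6.2),
$$\sum_{i\le\ell}\tau_i^{-1}\big(\|w\|_{(i)}+\|\mathbf Xw\|_{(i)}+\|\mathbf Yw\|_{(i)}\big)+\xi^{-1}\le C2^{-2k_j}Z_* .\tag{6.4}$$
Differentiate the weak form of the equation in $y$. The boundary datum $\partial_yb$ contributes $O(1)$ to the energy norm of $\partial_yw$. The other terms contain $w$, $\mathbf Xw$ or $\mathbf Yw$, multiplied by $\partial_yXG$, $\partial_yYG$ or $\partial_yV$. These coefficients are $O(\xi P^5/\tau)$ where $G\le2P^4$. Elsewhere they are bounded by a power of $\xi$ and contribute negligibly. The energy inequality and (6.4) yield (6.3). ∎

We now use the arithmetic hypothesis. Let $\psi^*$ be a harmonic conjugate of $\psi^0$. Its periods in $\mathcal U$ are generated by the numbers $2\pi2^k\alpha_c^0$ with $k\ge-\ell$, and each $\xi2^k\alpha^0_c$ is an integer. Therefore
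$$\mathsf e=\xi^{1/2}\exp\big(-\xi(s+iy-i\psi^*)\big)$$
is *single valued*. It satisfies $X\mathsf e=Y\mathsf e=0$ and $\int_0^\infty|\mathsf e|^2ds=\frac12$. We tacitly cut it off so that $2^{-\theta}s<\frac12$. The resulting errors are $O(\xi^Ce^{-c\tau})$, hence negligible.

Let $\bar L_0=\frac12(X+iY)$. By (1.3),
$$\bar L=\bar L_0+i\,\frac{\bar L_0\Gamma+\psi^1_{\bar v}}{1-i\Gamma_y}\,\partial_y,\qquad\text{while}\qquad\mathbf D=\bar L_0+\xi(\bar L_0\Gamma).$$
Where $G\le3P^4$, (6.1) gives $|\bar L_0\Gamma|\le CP^5/\xi$ and $|\Gamma_y|+|\partial_y\bar L_0\Gamma|\le CP^5/\tau$. So for $\phi(v,y)$ supported there, each of
$$\bar L(\mathsf e\phi)-\mathsf e\mathbf D\phi,\qquad\bar L^*(\mathsf e\phi)-\mathsf e\mathbf D^*\phi,\qquad\xi^{-1}\bar M(\mathsf e\phi)\tag{6.5}$$
is bounded pointwise by $CP^{10}|\mathsf e|\big(\tau^{-1}|\phi|+\xi^{-1}|\partial_y\phi|\big)$.

Set $w_1=\chi_1(\theta)\chi_2(G/P^4)w$. Here $\chi_1$ has compact support in $(-\ell,0)$ and equals $1$ on $[1-\ell,-1]$, while $\chi_2$ equals $1$ on $[0,2]$ and vanishes beyond $3$. By Lemma 10 and (6.4), both $\phi=w_1$ and $\phi=\mathbf D^*w_1$ satisfy
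$$\sum_i\big(\tau_i^{-1}\|\phi\|_{(i)}+\xi^{-1}\|\partial_y\phi\|_{(i)}\big)\le2^{-k_j}Z_* .\tag{6.6}$$
For these two functions, the norms of the quantities (6.5), summed over all slabs, are therefore $o(Z_*)$.

Furthermore $\mathcal Hw_1=\phi_1+\phi_2$, where $\phi_1$ is the contribution of the derivatives of $\chi_1$ in the top slab $-1\le\theta\le0$. By (5.1) and Lemma 10,
$$\|\phi_1\|\le C,\qquad\xi^{-1}\|\partial_y\phi_1\|=o(Z_*),\qquad\sum_i\|\phi_2\|_{(i)}=o(Z_*).\tag{6.7}$$

For a compactly supported function $U$ on the cover, let $U^\natural$ be the sum of $U/\mathcal J$ over the sheets. This operation is isometric on each slab. It commutes with $\bar L$, with $2^\theta\bar M$, and with the adjoints of $\bar L$ on the cover and on $\Omega_\lambda$.

Return to the Euclidean metric, and let $\vartheta$ be the $(0,1)$ form metrically dual to $\bar L$. Define
$$U=\mathsf ew_1,\qquad\mathbf U=U^\natural\vartheta.$$
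Since $\bar L$ is tangential, $\mathbf U$ is a smooth form in the domain of $\bar\partial^*$, and $\bar\partial^*\mathbf U=(\bar L^*U)^\natural$.

**Lemma 11.** *If $f\in L^2$ and $Nf\in H^1$, then*
$$|\langle\mathbf U,f\rangle|\le o(Z_*)\|f\|+C\xi^{-1}\|Nf\|_{H^1},$$
*uniformly in $f$.*

*Proof.* With $u=Nf$,
$$\langle\mathbf U,f\rangle=\langle\bar\partial\mathbf U,\bar\partial u\rangle+\langle\bar\partial^*\mathbf U,\bar\partial^*u\rangle.$$
The normal component of $u$ and the $(0,2)$ form $\bar\partial u$ both lie in $H_0^1$, with norms $O(\|f\|)$. By Hardy's inequality, they still have $L^2$ norms $O(\|f\|)$ after division by $2^{-\theta}s$. Multiplication of $\mathsf e$ by $2^{-\theta}s$ gains a factor $\tau^{-1}$ in $L^2(ds)$.

The form $\bar\partial\mathbf U$ is a combination of $U^\natural$, $(\bar LU)^\natural$ and $(2^\theta\bar MU)^\natural$, with smooth coefficients. So (6.4)–(6.6) show that the first term is $o(Z_*)\|f\|$.

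In the second term we may replace $\bar\partial^*\mathbf U$ by $(\mathsf e\mathbf D^*w_1)^\natural$, at the same cost. Moving $\bar\partial^*$ to the other side gives
$$\big\langle(\bar L(\mathsf e\mathbf D^*w_1))^\natural,u_1\big\rangle+\big\langle(2^\theta\bar M(\mathsf e\mathbf D^*w_1))^\natural,u_2\big\rangle,$$
where $u_1,u_2$ are components of $u$ and $u_2$ vanishes on the boundary. The term with $u_2$ is $o(Z_*)\|f\|$, by Hardy's inequality and (6.5).

By (6.5)–(6.7), the term with $u_1$ equals $\frac14\langle(\mathsf e\phi_1)^\natural,u_1\rangle+o(Z_*)\|f\|$. Finally write $\mathsf e=i\xi^{-1}\partial_y\mathsf e$, integrate by parts, and use (6.7). ∎

*Proof of Proposition 2.* Let $0\le\chi_3(\theta)\le1$ equal $1$ on the $n$-th slab and be supported in that slab and its two neighbors. On the cover, Lemma 10 gives
$$\|\chi_3U\|\le CZ_*,\qquad\langle U,\chi_3U\rangle\ge cZ_*^2 .$$
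The first derivatives of $\chi_3U$ in the variables $(x,\theta,2^ny)$ have norms $O(\tau_nZ_*)$. Let $U'$ be its mollification in these variables at scale $\tau_n^{-2}$, so that $\|U'-\chi_3U\|=o(Z_*)$. The smooth form $f=(U')^\natural\vartheta/|\vartheta|^2$ satisfies
$$\|f\|_{H^q}\le C_q\tau_n^{2q}Z_*\qquad\text{for all integers }q\ge0 .\tag{6.8}$$

Let $U_k$ and $U'_k$ be the contributions of the $k$-th slab to $U^\natural$ and $(U')^\natural$, viewed on $0\le\theta<1$. Then
$$\langle\mathbf U,f\rangle=\sum_{k\le\ell}\ \sum_{|k'-n|\le1}\langle U_k,U'_{k'}\rangle.$$
The diagonal terms add up to $\langle U,U'\rangle$, whose real part is at least $cZ_*^2$.

The other terms pair different frequencies. Mollification commutes with $\partial_y$, so (6.6) gives
$$\|(\partial_y+i\tau_k)U_k\|+\|(\partial_y+i\tau_k)U_k'\|\le C\tau_k2^{-k_j}Z_* .$$
Also $\|U_k\|\le CZ_*\max(1,\tau_k/\tau_n)$ by (5.1) and (6.2). For $k\ne k'$ we have $|\tau_k-\tau_{k'}|\ge\frac12\max(\tau_k,\tau_{k'})$. One integration by parts therefore bounds each off-diagonal term by $C2^{-k_j}Z_*^2$. There are at most $3\ell=2^{o(k_j)}$ of them. Hence $|\langle\mathbf U,f\rangle|\ge cZ_*^2$.

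Suppose that $N$ maps $C^\infty(\overline{\Omega_\lambda})$ into $H^1$. By the closed graph theorem, $\|Nf\|_{H^1}\le C\|f\|_{H^q}$ for some fixed $q$. Lemma 11 and (6.8) then give $\xi Z_*\le C\tau_n^{2q}$. But $\xi\ge2^n$, $Z_*\ge c2^{-5n/8}$ and $\tau_n=m2^{3k_j}$. Thus
$$2^{3n/8}\le C\big(j2^{3k_j}\big)^{2q}.$$
This is impossible for large $j$, since $n\ge k_{j+1}/32$ and $k_{j+1}/k_j\to\infty$. ∎

**Comments.** The two growth conditions on $k_j$ in (1.1) serve the two halves of the proof. The condition $k_{j+1}/k_j\to\infty$ lets a resonant singularity outrun any fixed loss of derivatives. The condition $k_{j+1}\le k_j^2$ makes the weight of §4 vary slowly enough to be unaffected by the edge of $\mathcal K$.

We have not decided the parameters that are neither typical nor resonant; they form a set of dimension zero. The proof of Lemma 2 does not show whether a given number such as $\sqrt2$ is typical. That is a question about the binary expansions of $\xi$ and $\sqrt2\,\xi$.

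## References

[A] S. Agmon, *Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations*, Princeton University Press, 1982.

[B] D. Barrett, *Behavior of the Bergman projection on the Diederich–Fornæss worm*, Acta Math. **168** (1992), 1–10.

[BS1] H. Boas and E. Straube, *Equivalence of regularity for the Bergman projection and the $\bar\partial$–Neumann operator*, Manuscripta Math. **67** (1990), 25–33.

[BS2] ———, *Sobolev estimates for the $\bar\partial$–Neumann operator on domains in $\mathbb C^n$ admitting a defining function that is plurisubharmonic on the boundary*, Math. Z. **206** (1991), 81–88.

[BS3] ———, *De Rham cohomology of manifolds containing the points of infinite type, and Sobolev estimates for the $\bar\partial$–Neumann problem*, J. Geom. Anal. **3** (1993), 225–235.

[BS4] ———, *Global regularity of the $\bar\partial$–Neumann problem: a survey of the $L^2$-Sobolev theory*, Several Complex Variables, MSRI Publ. **37** (1999), 79–111.

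[Ca1] D. Catlin, *Subelliptic estimates for the $\bar\partial$–Neumann problem on pseudoconvex domains*, Ann. of Math. **126** (1987), 131–191.

[Ca2] ———, *Global regularity of the $\bar\partial$–Neumann problem*, Proc. Sympos. Pure Math. **41** (1984), 39–49.

[Ch1] M. Christ, *Global $C^\infty$ irregularity of the $\bar\partial$–Neumann problem for worm domains*, J. Amer. Math. Soc. **9** (1996), 1203–1214.

[Ch2] ———, *Remarks on global irregularity in the $\bar\partial$–Neumann problem*, Several Complex Variables, MSRI Publ. **37** (1999), 161–198.

[CF] M. Christ and S. Fu, *Compactness in the $\bar\partial$–Neumann problem, magnetic Schrödinger operators, and the Aharonov–Bohm effect*, Adv. Math. **197** (2005), 1–40.

[DF] K. Diederich and J. E. Fornæss, *Pseudoconvex domains: an example with nontrivial Nebenhülle*, Math. Ann. **225** (1977), 275–292.

[E] P. Erdős, *On the smoothness properties of a family of Bernoulli convolutions*, Amer. J. Math. **62** (1940), 180–186.

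[FK] G. Folland and J. J. Kohn, *The Neumann Problem for the Cauchy–Riemann Complex*, Princeton University Press, 1972.

[GW] S. Greenfield and N. Wallach, *Global hypoellipticity and Liouville numbers*, Proc. Amer. Math. Soc. **31** (1972), 112–114.

[H] L. Hörmander, *$L^2$ estimates and existence theorems for the $\bar\partial$ operator*, Acta Math. **113** (1965), 89–152.

[K] J.-P. Kahane, *Sur la distribution de certaines séries aléatoires*, Mém. Soc. Math. France **25** (1971), 119–122.

[LW] A. Laptev and T. Weidl, *Hardy inequalities for magnetic Dirichlet forms*, Oper. Theory Adv. Appl. **108** (1999), 299–305.

[LS] B. Liu and E. Straube, *Diederich–Fornæss index and global regularity in the $\bar\partial$–Neumann problem: domains with comparable Levi eigenvalues*, arXiv:2207.14197.

[Y] Y. Yuan, *Compactness of the $\bar\partial$–Neumann operator without property (P)*, arXiv:2612.33549.
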